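\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=1.1in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\e}{\epsilon}
\newcommand{\mc}{\mathcal}
\newcommand{\pO}{\partial\Omega}
\newcommand{\Sph}{\mathbb S^{d-1}}
\newcommand{\dd}{\mathsf d}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\ord}{ord}

\title[The Weyl law for thin barriers]{The Weyl Law for Resonances of Thin Barriers of Arbitrary Shape}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 35P20, 35B34; Secondary 35P25, 32C38}
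\keywords{resonances, Weyl law, delta potentials, layer operators, singular values}

\begin{document}

\begin{abstract}
We count the resonances of $-\Delta+V\delta_{\pO}$, the model for a quantum corral, where $\Omega\subset\R^d$ is a bounded piecewise smooth domain of any shape and $d\geq3$ is odd. For almost every smooth real $V$, the number of resonances of modulus at most $r$ is asymptotic to $c_\Omega r^d$, with $c_\Omega>0$ depending only on $\Omega$, and the rescaled resonances have a limiting distribution. The same law holds for almost every potential filling $\Omega$. To our knowledge, such asymptotics were previously known only for balls. We also prove a Weyl law for the purely imaginary resonances of every strictly star-shaped obstacle, for which Lax and Phillips gave upper and lower bounds.

Both results follow from the existence of a limiting distribution for the exponentially large singular values of the continued free resolvent. The new tool is a theorem which transfers exponentially accurate approximation by Gaussians from one sequence of frequencies to all large frequencies.
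\end{abstract}

\maketitle

\section{Introduction}

A quantum corral confines waves by a wall which is thin and partially transparent. The usual model replaces the wall by a delta function on the boundary of a domain $\Omega\Subset\R^d$, giving the operator $-\Delta+V\delta_{\pO}$. Its \emph{resonances} are the poles of the meromorphic continuation of $(-\Delta+V\delta_{\pO}-\lambda^2)^{-1}$ from $\Im\lambda\gg1$. They take the place of eigenvalues in expansions of waves \cite{GS}. For strictly convex $\Omega$, Galkowski \cite{Ga} proved a Sabine law which locates the resonances closest to the real axis. Here we ask about all of the resonances. If $N(r)$ is the number with modulus at most $r$, is there a Weyl law
\begin{equation}\label{e:weyl}
N(r)\sim c\,r^d\,?
\end{equation}

This question is as old as the counting of resonances. For potentials on the line, \eqref{e:weyl} was proved by Zworski \cite{Z1}. In odd dimensions $d\geq3$, the bound $N(r)=O(r^d)$ is due to Melrose \cite{Me} for obstacles and to Zworski \cite{Z3} for potentials. Asymptotics are known for radial potentials with a jump and for the ball as an obstacle \cite{Z2,St}, where variables separate. Christiansen \cite{Ch2}, Dinh--Vu \cite{DV} and Dinh--Nguy\^en \cite{DN} used the radial case to obtain \eqref{e:weyl} and a limiting distribution for generic potentials in a ball; see also the recent work of Cunningham \cite{Cu}. For other supports much less is known. Christiansen--Hislop \cite{CH} showed that generically $\limsup\log N(r)/\log r=d$, and Sj\"ostrand \cite{Sj} counted semiclassical resonances in thin rectangles near the real axis for randomly perturbed potentials with strictly convex support. Some restriction on $V$ is needed, since there are nonzero complex potentials with no resonances at all \cite{Ch1}.

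To see what the constant should be, let $R_0(\lambda)$ be the free resolvent. For $d$ odd,
\begin{equation}\label{e:stone}
R_0(\lambda)-R_0(-\lambda)=\frac{i\lambda^{d-2}}{2(2\pi)^{d-1}}\,T(\lambda),\qquad T(\lambda)(x,y):=\int_{\Sph}e^{i\lambda\omega\cdot(x-y)}d\omega.
\end{equation}
When $\Im\lambda<0$, $R_0(-\lambda)$ is small, while $T(\lambda)$ has about $|\lambda|^{d-1}$ exponentially large singular values $s_j$. Resonances are zeros of a determinant of $I+VR_0(\lambda)$. In the absence of cancellation this determinant is about as large as the product of the large $s_j$. We therefore expect the density of resonances to be $\frac1{2\pi}\Delta\sum_j\log^+s_j(T(\lambda))$. There are then two problems: to rule out cancellation, and to show that this sum has asymptotics when there are no Bessel functions with which to compute it. The second is the more serious.

Throughout, $d\geq3$ is odd and $\Omega\neq\emptyset$ is a bounded open set whose boundary is Lipschitz and is a finite union of compact subsets of smooth embedded hypersurfaces. We treat barriers and ordinary potentials together by writing
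$$P_V=-\Delta+V\mu,$$
defined by its quadratic form, where $V$ is real and bounded and $\mu$ is either
\begin{enumerate}
\item the surface measure $\delta_{\pO}$, or
\item $\chi\,dx$, with $\chi$ bounded, $\chi=0$ outside $\Omega$, and $\chi\geq c_\e\exp(-\dist(x,\pO)^{-\e})$ in $\Omega$ for every $\e>0$.
\end{enumerate}
In the second case one may take $\chi=1_\Omega$ or a suitable $\chi\in C_c^\infty(\R^d)$.

To give a meaning to ``almost every $V$'', choose units so that $\overline\Omega\subset(-1,1)^d$ and let
\begin{equation}\label{e:random}
V=g\Big(V_0+\sum_{k\in\mathbb Z^d}a_k\xi_k\psi_k\Big),\qquad\psi_k(x)=\cos(k\cdot x)+\sin(k\cdot x).
\end{equation}
Here $V_0$ is any bounded real Borel function, $g\in[1,2]$ and $\xi_k\in[-1,1]$ are independent and uniformly distributed, $\sum a_k<\infty$, and $a_k\geq c_\e e^{-|k|^\e}$ for every $\e>0$. For example, with $a_k=c\exp(-\log^2(2+|k|))$ the series is smooth, and is as small in $C^\infty$ as we like.

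\begin{theorem}[Weyl law]\label{t:weyl}
There is a measure $\mathfrak m_\Omega$ on $\{\Im z\leq0\}$, homogeneous of degree $d$ and depending only on $\Omega$, such that for $V$ as in \eqref{e:random}, almost surely
$$r^{-d}\sum_{\lambda\text{ resonance of }P_V}\varphi(\lambda/r)\to\int\varphi\,d\mathfrak m_\Omega\quad\text{as }r\to\infty,\quad\text{for all }\varphi\in C_c(\C).$$
In particular, almost surely
$$N(r)=(c_\Omega+o(1))r^d,\qquad c_\Omega:=\mathfrak m_\Omega(\{|z|\leq1\})\in(0,\infty).$$
The constant is the largest possible: for every bounded real $V$, $\int_1^rN(t)\frac{dt}t\leq(\frac{c_\Omega}d+o(1))r^d$.
\end{theorem}

Our second theorem concerns impenetrable walls and involves no randomness. Lax and Phillips \cite{LP} showed that the number of purely imaginary resonances of a star-shaped obstacle lies between two multiples of $r^{d-1}$, determined by an inscribed and a circumscribed ball. We show that there is an asymptotic formula.

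\begin{theorem}[Purely imaginary resonances]\label{t:imag}
Let $\Omega$ be smooth and strictly star-shaped. Let $N_{\rm im}(r)$ be the number of resonances of the Dirichlet Laplacian on $\R^d\setminus\overline\Omega$ in $-i(0,r]$, each counted with the dimension of its space of resonant states. Then $\lim_{r\to\infty}r^{1-d}N_{\rm im}(r)$ exists and is positive and finite.
\end{theorem}

Both theorems rest on the following property of the free resolvent.

\begin{theorem}[Singular values]\label{t:sing}
Let $T(\lambda)$ act on $L^2(\Omega)$. For every $z\in\C\setminus\{0\}$ there is a nonincreasing function $n_z:\R\to[0,\infty)$ such that, at each point $t$ where $n_z$ is continuous,
$$\lim_{h\to0}h^{d-1}\#\{j:s_j(T(z/h))>e^{t/h}\}=n_z(t).$$
Moreover $\Phi(z):=\lim_{h\to0}h^d\sum_j\log^+s_j(T(z/h))=\int_0^\infty n_z(t)\,dt$.
\end{theorem}

\begin{remark}
The proofs give
$$\mathfrak m_\Omega=\frac1{2\pi}\Delta(1_{\Im z<0}\Phi),\qquad c_\Omega=\frac d{2\pi}\int_{-\pi}^0\Phi(e^{i\theta})d\theta,\qquad\lim r^{1-d}N_{\rm im}(r)=\tfrac12n_{-i}(0).$$
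Thus a barrier on $\pO$ and a potential filling $\Omega$ have the same leading distribution of resonances. We obtain no closed formula for $\Phi$ and no rate of convergence. Theorem \ref{t:weyl} does not decide \eqref{e:weyl} for an individual potential such as $V\equiv1$.
\end{remark}

Limits of the kind in Theorem \ref{t:sing} are known when they can be described by an envelope of plurisubharmonic functions, as in Berman--Boucksom \cite{BB}, or by an obstacle problem in one complex variable, as in Hitrik--Sj\"ostrand--Vogel \cite{HSV}. We know of no such description here, and instead compare different values of $h$ directly. By a \emph{Gaussian} we mean a family $c\,e^{q(w)/h}$, $w\in\C^n$, where the vector $c\in\C^J$ and the polynomial $q$ of degree at most two are independent of $h$.

\begin{theorem}[Sums of Gaussians]\label{t:gauss}
Let $G,G_1,\dots,G_M$ be Gaussians, $D\subset\C^n$ a closed polydisc, $U$ a neighborhood of $D$, and $\e>0$. Suppose that along some sequence $h\to0$,
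$$G=\sum a_\alpha G_\alpha\quad\text{with scalar }a_\alpha\text{ holomorphic on }U\text{ and }|a_\alpha|\leq e^{-\e/h}.$$
Then for all small $h$, $G=\sum a_\alpha G_\alpha$ with $a_\alpha$ holomorphic near $D$ and $|a_\alpha|\leq1$ on $D$.
\end{theorem}

\subsection{Outline of the article}
Section \ref{s:prelim} collects estimates on entire functions. In Section \ref{s:sing} we express the number of large singular values in terms of approximation of coherent states and deduce Theorem \ref{t:sing} from Theorem \ref{t:gauss}. In Section \ref{s:weyl} we rule out cancellation in the determinant and prove Theorem \ref{t:weyl}. As in \cite{Sj}, a random multiplication operator suffices for this because the resolvent kernel is symmetric. Section \ref{s:imag} combines Theorem \ref{t:sing} with the monotonicity argument of \cite{LP} to prove Theorem \ref{t:imag}.

Theorem \ref{t:gauss} is proved in the appendices, which can be read independently. Appendix \ref{a:gauss} shows that its hypothesis implies a statement of finite dimensional linear algebra in which $h$ does not appear. The passage from exponentially weighted holomorphic functions to sheaves filtered by growth is modeled on the Riemann--Hilbert correspondences of D'Agnolo--Kashiwara \cite{DK} and Kuwagaki \cite{Ku}, although we use no results from those papers. The analytic input, the existence of Gaussian vectors in certain representations of the Heisenberg group, is proved in Appendix \ref{a:vector}.

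\section{Preliminaries}\label{s:prelim}

\subsection{Notation}
The product $x\cdot y$ on $\C^d$ is bilinear, and $\|\nu\|$ is the total variation of a measure $\nu$. Inequalities involving $h$ are asserted for small $h$ once all other parameters are fixed. By the min-max principle,
\begin{equation}\label{e:minmax}
\|S_1a\|\leq M(\|S_2a\|+\e\|a\|)\ \text{ for all }a\quad\Longrightarrow\quad s_j(S_1)\leq M(s_j(S_2)+\e).
\end{equation}
Polynomials of degree at most $l$ on $\Sph$ form a space of dimension $O(l^{d-1})$. Hence, expanding $e^{-i\lambda\omega\cdot y}$ in Taylor series, on either $L^2(\Omega)$ or $L^2(\mu)$ we have
\begin{equation}\label{e:decay}
s_j(T(\lambda))\leq\exp\big(C(1+|\lambda|)-cj^{1/(d-1)}\big).
\end{equation}
Finally, for each $\e>0$, all $x\in\supp\mu$ and small $\varrho$,
\begin{equation}\label{e:balls}
\exp(-\varrho^{-\e})\leq\mu(B(x,\varrho))\leq C\varrho^{d-1}.
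\end{equation}

\subsection{Entire functions}
We say that $u$ has \emph{type} $C_0$ if it is entire on $\C^d$ and $|u(x)|\leq e^{C_0(1+|x|)/h}$.

\begin{lemma}\label{l:bw}
Fix $C_0,A>0$. There is $C$ such that for $u$ of type $C_0$ and $x\in\C^d$ with $\dist(x,\Omega)\leq1$,
\begin{equation}\label{e:bw}
|u(x)|\leq h^{-C}e^{C\dist(x,\Omega)^{1/2}/h}\big(\|u\|_{L^2(\Omega)}+e^{-A/h}\big).
\end{equation}
If also $(h^2\Delta+z^2)u=0$ for a fixed $z\notin\R$, then, with $C$ depending on $z$,
\begin{gather}
|\nabla u(x)|\leq h^{-C}\big(\sup\nolimits_{\supp\mu}|u|+e^{-A/h}\big)\quad\text{for }\dist(x,\Omega)\leq h^2,\label{e:markov}\\
\|u\|_{L^2(\Omega)}\leq e^{h^{-1/2}}\big(\|u\|_{L^2(\mu)}+e^{-A/h}\big).\label{e:mu}
\end{gather}
\end{lemma}

\begin{proof}
On a large ball, $u$ is within $e^{-A/h}$ of a Taylor polynomial of degree $O(1/h)$. Each point of $\overline\Omega$ lies in a parallelepiped contained in $\overline\Omega$ and congruent to a fixed one. Expand the polynomial in products of Legendre polynomials on this parallelepiped. The $k$th Legendre polynomial is bounded by $e^{Ck\sqrt\delta}$ within distance $\delta$ of $[-1,1]$, and \eqref{e:bw} follows.

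Now let $H$ be harmonic in $\Omega$ and equal to $u$ on $\pO$. Then $u-H\in H_0^1(\Omega)$ and $(-h^2\Delta-z^2)(u-H)=z^2H$. Since $z^2\notin[0,\infty)$, we get $\|u\|_{L^2(\Omega)}\leq C\sup_{\pO}|u|$. As $\pO\subset\supp\mu$, \eqref{e:bw} and Cauchy's estimate give \eqref{e:markov}. If $M:=\sup_{\supp\mu}|u|\geq e^{-A/h}$, then \eqref{e:markov} shows that $|u|\geq M/2$ on a ball of radius $h^{C}$ centered in $\supp\mu$. So \eqref{e:balls} gives \eqref{e:mu}.
\end{proof}

\begin{lemma}\label{l:kernel}
For $\eta,A>0$ there are $C>0$ and even functions $k_h(t)=\int_{-C}^Ce^{it\tau/h}d\kappa_h(\tau)$ with $\|\kappa_h\|\leq C/h$, such that $|k_h(t)|\leq e^{(C|\Im t|-A)/h}$ for $|t|\geq\eta$ and
$$\Big|\int_{-\eta}^\eta k_h(t)\psi(t)dt-\psi(0)\Big|\leq e^{-A/h}\sup_{|t|\leq\eta}|\psi|$$
for all $\psi$ holomorphic near the disc $|t|\leq\eta$.
\end{lemma}

\begin{proof}
Take $k_h(t)=\frac{\sin(L^2t/h)}{\pi t}\big(\frac{\sin t}t\big)^{\lceil L/h\rceil}$ with $L$ large, and use $|\frac{\sin t}t|\leq e^{C_\eta|\Im t|-c_\eta}$ for $|t|\geq\eta$. For the last assertion, write the first sine as two exponentials and move the contours to the upper and lower halves of $|t|=\eta$. The pole contributes $\psi(0)$.
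\end{proof}

\section{Singular Values of the Free Resolvent}\label{s:sing}

In this section we prove Theorem \ref{t:sing}, assuming Theorem \ref{t:gauss}. Fix $z$ and let $X=iz\Omega$ and $Y=-X$. These are subsets of $\C^d$, with the measure carried over from $\Omega$, and \eqref{e:bw} holds for both. Then $T=T(z/h):L^2(Y)\to L^2(X)$ has kernel $\mc E(x+y)$, where
$$\mc E(x)=\int_{\Sph}e^{x\cdot\omega/h}d\omega,\qquad h^2\Delta\mc E=\mc E.$$
Theorem \ref{t:gauss} concerns flat space, so we replace the sphere by a thin shell. Let $T_\eta:L^2(Y)\to L^2(X\times[-\eta,\eta]_s)$ have kernel $\mc E(x+\sqrt{1+s}\,y)$, and put
$$\mc N_k(S,t)=\sum_j(h\log s_j(S)-t)_+^k.$$

\begin{prop}\label{p:thick}
Let $t\in\R$ and $0<\gamma<1$. For all small enough $\eta$,
$$(1-\gamma)\,\mc N_2(T,t+\gamma)\leq2h\log(1/\eta)\,\mc N_1(T_\eta,t)\leq(1+\gamma)\,\mc N_2(T,t-\gamma).$$
\end{prop}

\begin{prop}\label{p:transfer}
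Let $t\in\R$ and $0<\gamma<1$. For all small enough $\eta$,
$$\limsup_{h\to0}h^d\mc N_1(T_\eta,t+\gamma)\leq\liminf_{h\to0}h^d\mc N_1(T_{2\eta},t-\gamma).$$
\end{prop}

\begin{proof}[Proof of Theorem \ref{t:sing}]
By \eqref{e:decay}, the functions $n^h(t)=h^{d-1}\#\{j:s_j(T)>e^{t/h}\}$ are locally uniformly bounded and vanish for $t\geq C$. Hence the functions
$$h^{d-1}\mc N_2(T,t)=2\int_t^\infty(t'-t)n^h(t')dt'$$
are locally uniformly Lipschitz. Combining the propositions and letting $\eta\to0$ and then $\gamma\to0$ shows that they converge for each $t$. So all subsequential limits of the monotone functions $n^h$ agree almost everywhere, which proves the theorem.
\end{proof}

In proving the propositions we take $\gamma$ small and allow errors $C\gamma$, where $C$ depends only on $\Omega,z,t$. We put $A=|t|+1$.

\subsection{From the sphere to a shell}

\begin{proof}[Proof of Proposition \ref{p:thick}]
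We compare the transposes. For $a\in L^2(X)$ let $u_a(y)=\int_X\mc E(x+y)a(x)dx$, and for $a\in L^2(X\times[-\eta,\eta])$ let
$$v_a(y)=\int_{-\eta}^\eta u_{a(\cdot,s)}(\sqrt{1+s}\,y)ds,\qquad M_ja=\int_{-\eta}^\eta s^ja(\cdot,s)ds.$$
Thus $T^ta=u_a|_Y$ and $T_\eta^ta=v_a|_Y$. Write $|u|_r$ for the supremum of $|u|$ within distance $r$ of $Y$. By \eqref{e:bw} there is $r>0$ such that
$$|u|_{2r}\leq e^{\gamma/h}\big(\|u\|_{L^2(Y)}+e^{-A/h}\|a\|\big)\quad\text{for }u=u_a\text{ or }v_a.$$
Define $\Theta_j^\pm$ by $u((1+s)^{\pm1/2}y)=\sum s^j\Theta_j^\pm u(y)$. By Cauchy's estimate, $|\Theta_j^\pm u|_0\leq\e^{-j}|u|_r$ for some $\e>0$ independent of $\eta$.

Since $v_a=\sum_j\Theta_j^+u_{M_ja}$ and $\|M_j\|\leq\eta^j$, the Cauchy--Schwarz inequality and \eqref{e:minmax} give
\begin{equation}\label{e:up}
s_i(T_\eta)\leq e^{2\gamma/h}\Big(s_i\Big(\bigoplus_{j\geq0}(4\eta/\e)^jT\Big)+e^{-A/h}\Big).
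\end{equation}

For the converse, let $N=\lceil C_1/(h\log(1/\eta))\rceil$ with $C_1$ large, and take $\eta<\e^2$. The operator $\mc P=h^2\Delta-1$ multiplies the integrand of $v_a$ by $s$. So on $Y$, for $j<N$,
$$\sum_{k<N}\Theta_k^-\mc P^{j+k}v_a=u_{M_ja}+O\big((\eta/\e)^Ne^{C/h}\|a\|\big)=u_{M_ja}+O(e^{-A/h}\|a\|).$$
For $k\leq1/h$, Cauchy's estimate with steps $r/k$ gives $|\mc P^kv|_r\leq C_r^k|v|_{2r}$. If $\eta$ is small, any fixed constant to the power $N$ is at most $e^{\gamma/h}$. Therefore
$$\|(T^tM_ja)_{j<N}\|\leq e^{3\gamma/h}\big(\|T_\eta^ta\|+e^{-A/h}\|a\|\big).$$
The map $a\mapsto(\eta^{-j}M_ja)_{j<N}$ has a right inverse of norm at most $\eta^{-1/2}C^N$, given by Legendre polynomials. Hence
\begin{equation}\label{e:low}
s_i\Big(\bigoplus_{j<N}\eta^jT\Big)\leq e^{5\gamma/h}\big(s_i(T_\eta)+e^{-A/h}\big),
\end{equation}
and $\|\eta^jT\|\leq e^{-A/h}$ for $j\geq N$. The proposition follows from \eqref{e:up}, \eqref{e:low} and the inequalities $x_+^2\leq2\theta\sum_{j\geq0}(x-j\theta)_+\leq(x+\theta)_+^2$, $\theta>0$.
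\end{proof}

\subsection{Reduction to coherent states}
We begin the proof of Proposition \ref{p:transfer}. By \eqref{e:bw}, we can choose $b\geq1/\gamma$ such that all functions of a fixed large type $C$ satisfy
\begin{equation}\label{e:gaussbw}
|u(x)|\leq e^{(\gamma+b\dist(x,X)^2/2)/h}\big(\|u\|_{L^2(X)}+e^{-A/h}\big),\qquad x\in\C^d,
\end{equation}
and likewise for $Y$. Choose $x_1,\dots,x_J\in X$ which are $(\gamma/b)^{1/2}$-dense in $X$, and let $y_j=-x_j$. Let $\mc H_j$ be the Fock space of entire functions with
$$\|f\|^2=(2\pi bh)^{-d}\int_{\C^d}|f(\zeta)|^2e^{-(2\Re(y_j\cdot\zeta)+|\zeta|^2/2b)/h}d\zeta.$$
The coherent states $e_{j,y}(\zeta)=e^{(y\cdot\zeta-b|y-y_j|^2)/h}$, $y\in\C^d$, are unit vectors, and
\begin{equation}\label{e:resolution}
f=\Big(\frac{2b}{\pi h}\Big)^d\int\langle f,e_{j,y}\rangle e_{j,y}\,dy,\qquad|f(\zeta)|\leq\|f\|e^{(\Re(y_j\cdot\zeta)+|\zeta|^2/4b)/h}.
\end{equation}
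For an entire function $f$ put
$$S_\eta f(x,s)=\int_{\Sph}f(\sqrt{1+s}\,\omega)e^{x\cdot\omega/h}d\omega,\qquad x\in X,\ |s|\leq\eta,$$
and let $S_\eta$ act on $\bigoplus\mc H_j$ through the sum of the components. By \eqref{e:resolution} it has the singular values of the operator on $L^2(\C^d)$ with kernel $(2b/\pi h)^{d/2}\mc E(x+\sqrt{1+s}\,y)\varpi(y)$, where $\varpi^2=\sum_je^{-2b|y-y_j|^2/h}$. The norm $\|\varpi u\|_{L^2(\C^d)}$ is bounded above by means of \eqref{e:gaussbw}, and is at least $e^{-5\gamma/h}\sup_Y|u|$ by the mean value inequality. By \eqref{e:minmax}, it is enough to prove Proposition \ref{p:transfer} for $S_\eta$ in place of $T_\eta$.

Define a nonnegative operator $B_j(\eta,t)$ on $\mc H_j$ by
$$\langle B_j(\eta,t)f_j,f_j\rangle=\min_{f_i\in\mc H_i,\ i<j}\Big(\sum_{i<j}\|f_i\|^2+e^{-2t/h}\|S_\eta(f_1+\dots+f_j)\|^2\Big).$$
The operators $I+B_j$ are the successive Schur complements of $I+e^{-2t/h}S_\eta^*S_\eta$, so the determinant of the latter is $\prod\det(I+B_j)$. Also
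\begin{equation}\label{e:dominate}
\langle B_je_{j,y},e_{j,y}\rangle\leq e^{-2t/h}\|S_\eta e_{j,y}\|^2\leq e^{(C-b|y-y_j|^2)/h}.
\end{equation}
Hence $\tr\min(1,B)=O(h^{-d})$ for $B=B_j$ and $B=e^{-2t/h}S_\eta^*S_\eta$. Since $0\leq\log(1+x)-\log^+x\leq\min(1,x)$, we obtain
\begin{equation}\label{e:count}
h^d\mc N_1(S_\eta,t)=\Big(\frac{2b}\pi\Big)^d\sum_j\int_0^\infty\!\!\int_{\C^d}\big\|1(B_j(\eta,t)>e^{2\tau/h})e_{j,y}\big\|^2dy\,d\tau+O(h).
\end{equation}

\begin{lemma}\label{l:coherent}
There is $C$, depending only on $\Omega,z,t$, such that the following holds for small $\eta$. Let $B^+=B_j(2\eta,t)$, $B^-=B_j(\eta,t+C\gamma)$, $y\in\C^d$, $\tau>0$ and $0<\beta<\gamma$. Then
$$\limsup_{h\to0}\|1(B^+\leq e^{2\tau/h})e_{j,y}\|>0\quad\Longrightarrow\quad\lim_{h\to0}\|1(B^->e^{2(\tau+3\beta)/h})e_{j,y}\|=0.$$
\end{lemma}

The lemma says that the upper limit of the integrand in \eqref{e:count} for $B^-$ at $\tau+3\beta$ is at most the lower limit of the integrand for $B^+$ at $\tau$. The integrands vanish for $\tau\geq C$ and are dominated by means of \eqref{e:dominate}. So Fatou's lemma, followed by $\beta\to0$, proves Proposition \ref{p:transfer}.

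\subsection{Proof of Lemma \ref{l:coherent}}
We may assume $\tau\leq C$. Along a sequence $h\to0$, the vector $f_j=1(B^+\leq e^{2\tau/h})e_{j,y}$ has $\langle f_j,e_{j,y}\rangle\geq c>0$, and there are $f_i\in\mc H_i$, $i<j$, with
$$\|f_i\|\leq e^{\tau/h},\qquad\|S_{2\eta}f\|\leq e^{(t+\tau)/h},\qquad f:=f_1+\dots+f_j.$$
We convert this into a relation between Gaussians, apply Theorem \ref{t:gauss}, and convert back. The conversion uses
$$\mc Lf(w)=(\pi h)^{-d/2}\int_{\R^d}f(\zeta)e^{(w\cdot\zeta+1-\zeta\cdot\zeta)/h}d\zeta,\qquad\mc Le_{i,y}=e^{(1+(w+y)\cdot(w+y)/4-b|y-y_i|^2)/h}.$$

\emph{Step 1: smallness of $S_{2\eta}f$.} Let $Z_1=\{\zeta\in\C^d:\zeta\cdot\zeta-1\in[-2\eta,2\eta]\}$, $Z_2=\R^d\setminus Z_1$ and $Z=Z_1\cup Z_2$. Put
$$\phi_k(\zeta)=\begin{cases}\Re(x_k\cdot\zeta)+|\zeta|^2/20b-t-\tau-C\gamma,&\zeta\in Z_1,\\|\zeta|^2/2-C,&\zeta\in Z_2.\end{cases}$$
We claim that for each $k\leq J$ there is a measure $\nu_k$ with
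\begin{equation}\label{e:rep}
\mc Lf(w)=\int_Ze^{(w\cdot\zeta-\phi_k(\zeta))/h}d\nu_k(\zeta),\qquad\|\nu_k\|\leq1.
\end{equation}
The part of the integral defining $\mc Lf$ over $Z_2$ has this form by \eqref{e:resolution}. The rest is
$$(\pi h)^{-d/2}\int_{|\rho^2-1|\leq2\eta}e^{(1-\rho^2)/h}u_\rho(\rho w)\rho^{d-1}d\rho,\qquad u_\rho(x):=\int_{\Sph}f(\rho\omega)e^{x\cdot\omega/h}d\omega.$$
Let $m_\rho=e^{\gamma/h}(\|u_\rho\|_{L^2(X)}+e^{-A/h})$, so that $\int m_\rho d\rho\leq e^{(t+\tau+2\gamma)/h}$. By \eqref{e:gaussbw}, the Cauchy data $u_\rho(x_k+(x',0))$ and $h\partial_du_\rho(x_k+(x',0))$ are $O(m_\rho e^{b|x'|^2/h})$. Apply to each of them the reproducing formula
$$v(x')=\Big(\frac{2b}{\pi h}\Big)^{d-1}\int_{\C^{d-1}}e^{2b(x'\cdot\bar\xi-|\xi|^2)/h}v(\xi)d\xi.$$
This writes the data as integrals of $e^{x'\cdot\omega'/h}$ against densities $O(h^{1-d}m_\rho e^{-|\omega'|^2/4bh})$. We solve $h^2\Delta u=u$ with these data by inserting the factors $\cosh(x_d\kappa/h)$ and $\kappa^{-1}\sinh(x_d\kappa/h)$, where $\kappa^2=1-\omega'\cdot\omega'$. Now $|\kappa|^{-1}$ is locally integrable on $\C^{d-1}$, and $\omega=(\omega',\pm\kappa)$ has $|\omega|^2\leq2|\omega'|^2+1$. Therefore
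$$u_\rho(x)=\int_{\omega\cdot\omega=1}e^{((x-x_k)\cdot\omega-|\omega|^2/10b)/h}d\nu_{k,\rho}(\omega),\qquad\|\nu_{k,\rho}\|\leq e^{\gamma/h}m_\rho.$$
Setting $x=\rho w$ and $\zeta=\rho\omega$ gives \eqref{e:rep} if $\eta$ is small in terms of $\gamma$ and $b$.

\emph{Step 2: a relation between Gaussians.} A \emph{$\delta$-shift} is an operator $F\mapsto e^{(\alpha\cdot\zeta+c)/h}F(\zeta+\alpha')$ with $|\alpha|,|\alpha'|,|c|\leq\delta$. Conjugation by $\mc L$, in either direction, takes $\delta$-shifts to $O(\delta)$-shifts. The unitary Weyl operators $\mathsf D(v)$ on $\mc H_j$, which take $e_{j,y}$ to a multiple of $e_{j,y+v}$, are $O_b(|v|)$-shifts for $|v|\leq1$. The projection onto $e_{j,y}$ equals
$$\Big(\frac{2b}{\pi h}\Big)^d\int_{\C^d}\langle e_{j,y},\mathsf D(v)e_{j,y}\rangle\mathsf D(v)dv,\qquad|\langle e_{j,y},\mathsf D(v)e_{j,y}\rangle|=e^{-b|v|^2/h}.$$
Truncate the integral to $|v|\leq\delta$ and divide by $\langle f_j,e_{j,y}\rangle$. This gives an integral $\mc A$ of $O_b(\delta)$-shifts against a bounded measure, with
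$$e_{j,y}=r-\sum_{i<j}\mc Af_i+\mc Af,\qquad\|r\|_{\mc H_j}=O(e^{-\delta^2/2h}).$$
Let $\mathbf e_k$ be the standard basis of $\C^J$ and $\mathbf1=\sum\mathbf e_k$. Apply $\mc L$, expand $r$ and the $f_i$ by \eqref{e:resolution}, and use \eqref{e:rep} in the $k$th component. We find that $\mc Le_{j,y}\mathbf1$ is an integral, with exponentially small coefficients, of the Gaussians
\begin{equation}\label{e:list}
e^{-\delta^2/4h}\mc Le_{j,y'}\mathbf1,\qquad e^{(\tau+\beta)/h}W\mc Le_{i,y'}\mathbf1\quad(i<j),\qquad e^{(\beta-\phi_k(\zeta))/h}We^{w\cdot\zeta/h}\mathbf e_k.
\end{equation}
Here $y'\in\C^d$, $\zeta\in Z$, and $W$ is an $O_b(\delta)$-shift in $w$.

\emph{Step 3: passing to all $h$.} Let $D_R$ be the polydisc of radius $R$. On $D_{R+1}$, the real parts of the phases in \eqref{e:list} tend to $-\infty$ quadratically in $y'$ and $\zeta$. So the part of the integral outside a large bounded set of parameters is $O(e^{-A'/h})$, with $A'$ as large as we like. It can be absorbed into exponentially small multiples of $J$ Gaussians of the third kind. Divide the remaining parameters into finitely many sets on which the phase is nearly constant in the parameter. This gives the hypothesis of Theorem \ref{t:gauss}. Hence for \emph{all} small $h$,
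\begin{equation}\label{e:allh}
\mc Le_{j,y}\mathbf1=\sum a_\alpha G_\alpha,\qquad|a_\alpha|\leq1\text{ on }D_R,
\end{equation}
with finitely many $G_\alpha$ from \eqref{e:list}.

Let $R_0$ and $A_1$ be constants, to be fixed in Step 4 independently of $\delta$ and $R$. On $D_{R_0}$ the Gaussians \eqref{e:list} are exponentially bounded, uniformly for small $\delta$, and those with $|y'|$ or $|\zeta|$ larger than some $R_1$ are $O(e^{-A_1/h})$. Choose $\delta$ small in terms of $R_1$, then $\delta'\ll\delta^2$, and finally $R\geq2/\delta'$ large. On $D_{R_0}$, $a_\alpha$ differs from its Taylor polynomial of degree $1/h$ by $O((2R_0/R)^{1/h})$. By Cauchy's formula in $v$, a monomial of degree $l\leq1/h$ is an integral of the functions $e^{w\cdot v/h}$, $v\in D_{\delta'}$, of mass at most $\delta'^{-l}$. So the Taylor polynomial is such an integral of mass at most $2^d$. Thus, up to $O(e^{-A_1/h})$ on $D_{R_0}$, each term of \eqref{e:allh} is an integral of $O(\delta')$-shifts of a Gaussian in \eqref{e:list} with $|y'|$ or $|\zeta|$ at most $R_1$.

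For $|y'|\leq R_1$, a $\delta$-shift of $e_{i,y'}$ has norm $e^{O(\delta)/h}$ in $\mc H_i$. We obtain $f_i'\in\mc H_i$ with
\begin{equation}\label{e:new}
\|f_j'\|\leq e^{-\delta^2/8h},\qquad\|f_i'\|\leq e^{(\tau+2\beta)/h}\quad(i<j),
\end{equation}
such that $f':=e_{j,y}-\sum_{i\leq j}f_i'$ satisfies, for each $k$ and $w\in D_{R_0}$,
\begin{equation}\label{e:rep2}
\mc Lf'(w)=\int e^{(w\cdot(\zeta+v)-\phi_k(\zeta))/h}d\nu_k'(\zeta,v)+O(e^{-A_1/h}),\qquad\|\nu_k'\|\leq e^{2\beta/h}.
\end{equation}
The integral is over $\zeta\in Z$, $|\zeta|\leq R_1$, and $v=O_b(\delta)$.

\emph{Step 4: smallness of $S_\eta f'$.} Let $x\in X$, $|s|\leq\eta$, $\rho_0=\sqrt{1+s}$, and choose $k$ with $|x-x_k|^2\leq\gamma/b$. Take $k_h$ from Lemma \ref{l:kernel}, with radius $\eta/10$ and with the constant $A$ there large in terms of $\Omega,z,t$. Since $k_h$ is even,
$$\psi(\zeta)=e^{x\cdot\zeta/\rho_0h}\big(k_h(\sqrt{\zeta\cdot\zeta}-\rho_0)+k_h(\sqrt{\zeta\cdot\zeta}+\rho_0)\big)$$
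is entire, of type $C_\eta$. Cauchy's estimates give $|(h\partial)^\alpha\psi(0)|\leq e^{C_\eta/h}(R_0/2)^{|\alpha|}$ for a suitable $R_0$. So $\psi(\zeta)=\int e^{w\cdot\zeta/h}d\ell(w)$, where $\ell$ has density $\sum_\alpha(h\partial)^\alpha\psi(0)w^{-\alpha}$ with respect to the Haar measure of the torus $|w_i|=R_0$. This fixes $R_0$, and we take $A_1=C_\eta+A$.

Integrate \eqref{e:rep2} against $\ell$. By polar coordinates and Lemma \ref{l:kernel}, the left side gives
$$(\pi h)^{-d/2}\rho_0^{d-1}e^{-s/h}S_\eta f'(x,s)+O(e^{t/h}).$$
On the right side we claim that $|\psi(\zeta+v)|e^{-\phi_k(\zeta)/h}\leq e^{(t+\tau+C\gamma)/h}$ if $\delta$ is small. For $\zeta\in Z_1$, $\sqrt{\zeta\cdot\zeta}$ is real, so the terms $k_h$ are at most $e^{\gamma/h}$ at $\zeta+v$. Moreover
$$\Re((x/\rho_0-x_k)\cdot\zeta)-|\zeta|^2/20b\leq5b|x/\rho_0-x_k|^2\leq C\gamma.$$
For $\zeta\in Z_2$ we have $||\zeta|-\rho_0|\geq\eta/3$, and the claim follows from the decay of $k_h$. Therefore $\|S_\eta f'\|\leq e^{(t+\tau+C\gamma)/h}$.

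With \eqref{e:new}, this shows that $\langle B^-u,u\rangle=O(e^{2(\tau+2\beta)/h})$ for $u=e_{j,y}-f_j'$. Since $\|f_j'\|\to0$, the lemma follows.\qed

\section{The Weyl Law}\label{s:weyl}

In this section we show that the determinant whose zeros are the resonances is almost surely as large as its singular values allow. We then count its zeros.

\subsection{The determinant}
Let $G(\lambda)$ be the operator on $L^2(\mu)$ with kernel $R_0(\lambda)(x,y)$. For a barrier it is the single layer operator. The nonzero resonances are the points where $I+VG(\lambda)$ is not invertible \cite{GS,DZ}, and we count them with the multiplicity of this holomorphic Fredholm family. For $\Im\lambda\geq0$ and $|\lambda|$ large we have $\|G(\lambda)\|\leq C|\lambda|^{-1/2}\log|\lambda|$. This is \cite[Theorem 1.2]{GS} for barriers, and follows from the bound $O(|\lambda|^{-1})$ on the cutoff free resolvent for potentials.

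For $\Im\lambda\leq0$ and $|\lambda|$ large, put
$$G_-=G(-\lambda),\quad K=G(\lambda)-G_-,\quad\tilde V=(I+VG_-)^{-1}V,\quad F(\lambda)=\det(I+\tilde VK).$$
Since $I+VG(\lambda)=(I+VG_-)(I+\tilde VK)$, all but finitely many resonances are the zeros of $F$. By \eqref{e:stone} and \eqref{e:decay}, uniformly for complex $V$ in bounded sets,
\begin{equation}\label{e:Fup}
\log|F(\lambda)|\leq\sum\log(1+Cs_j(K))\leq C|\lambda|^d.
\end{equation}
For real $\lambda$ we have $\|\tilde VK\|\leq\frac12$, and $T(\lambda)\geq0$ has bounded trace. So a continuous branch of the logarithm satisfies
\begin{equation}\label{e:Freal}
\log F(\lambda)=O(|\lambda|^{d-2}),\qquad\lambda\to\pm\infty.
\end{equation}

Now fix $z$ with $\Im z<0$ and let $\lambda=z/h$. Apply \eqref{e:bw}, \eqref{e:mu} and \eqref{e:minmax} first to $T$ and then to its transpose. This shows that the singular values of $T$ on $L^2(\mu)$ and on $L^2(\Omega)$ agree up to a factor $\exp(O(h^{-1/2}))$ and an exponentially small error. By \eqref{e:decay} and Theorem \ref{t:sing},
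\begin{equation}\label{e:Phi}
h^d\sum\log(1+Cs_j(K))\to\Phi(z),\qquad\tfrac12h^d\log\det(I+K^*K)\to\Phi(z).
\end{equation}

\subsection{Absence of cancellation}

\begin{prop}\label{p:nocancel}
Fix $z$ with $\Im z<0$ and let $V$ be as in \eqref{e:random}. With probability $1-O(h^2)$,
$$\log|F(z/h)|\geq\tfrac12\log\det(I+K^*K)-Ch^{\frac12-d}.$$
\end{prop}

\begin{proof}
We first bound the Hessian of $\log F$ with respect to $V$. As a function of $g$, $F$ is holomorphic in $|g|\leq20$, satisfies \eqref{e:Fup}, and equals $1$ at $g=0$. Hence $\int_1^2|\log|F||\,dg\leq Ch^{-d}$, and $|F|\geq e^{-B}$, $B:=h^{-d-2}$, with probability $1-O(h^2)$.

Consider a line through such a point along which one or two of the $\xi_k$ are increased by a common parameter $s$. Jensen's formula and the Borel--Carath\'eodory inequality in $|s|\leq20$ give
$$\partial_s^2\log F=-\sum(s-s_i)^{-2}+O(B),\qquad|s|\leq2,$$
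with $O(B)$ terms in the sum. So $|\partial_s^2\log F|\leq CB\e^{-2}$ outside a set of real $s$ of length $CB\e$. Take $\e$ to be a high power of $h$ and use Fubini's theorem and polarization. For any fixed $C_2$, with probability $1-O(h^2)$, all the derivatives $\partial_{\xi_k}\partial_{\xi_l}\log F$ with $|k|,|l|\leq h^{-C_2}$ are then $O(h^{-C})$. By the lower bound on $a_k$, on this event
\begin{equation}\label{e:hess}
|d^2\log F[\theta,\theta']|\leq e^{h^{-1/2}}\|\theta\|_\infty\|\theta'\|_\infty
\end{equation}
for all trigonometric polynomials $\theta,\theta'$ with frequencies $|k|\leq h^{-C_2}$.

We next show that \eqref{e:hess} bounds the resolvent. Let $Q=K(I+\tilde VK)^{-1}$, whose kernel is symmetric. Let $m$ be the maximum of $|Q(x,y)|$ on $(\supp\mu)^2$, attained at $(x_0,y_0)$. Since $|R_0(-\lambda)(x,y)|\leq C|x-y|^{2-d}e^{-c|x-y|/h}$, \eqref{e:balls} shows that $G_-$ has norm $O(h)$ on $L^\infty(\mu)$. From $Q=K-K\tilde VQ$ we get
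\begin{equation}\label{e:sQ}
s_j(Q)\leq C(1+m)\min(1,s_j(K)).
\end{equation}
The same identity shows that $Q(\cdot,y)/(1+m)$ is a solution of the Helmholtz equation of type $C$. By \eqref{e:markov} and symmetry, $Q$ varies by at most $h(1+m)$ within distance $h^{C_1}$ of $(x_0,y_0)$, for some $C_1$ which does not depend on $C_2$.

Put $R_+=G(\lambda)(I+VG(\lambda))^{-1}$ and $R_-=G_-(I+VG_-)^{-1}$. Then
$$R:=R_+-R_-=(I+G_-V)^{-1}Q(I+VG_-)^{-1},$$
so $R(x,y)=Q(x,y)+O(hm)$. We have $d\log F[\theta]=\tr(\theta R)$ and $dR_\pm[\theta']=-R_\pm\theta'R_\pm$, and hence
\begin{equation}\label{e:second}
-d^2\log F[\theta,\theta']=\iint\theta(x)\theta'(y)R(x,y)^2d\mu(x)d\mu(y)+\tr(\theta R\theta'R_-+\theta R_-\theta'R).
\end{equation}
Let $\theta$ be the multiple of $\prod_i\cos^{2M}((x_i-x_{0,i})/2)$, $M=\lceil h^{-2C_1-1}\rceil$, with $\int\theta\,d\mu=1$, and define $\theta'$ in the same way with $y_0$. This determines $C_2$. By \eqref{e:balls}, $\|\theta\|_\infty\leq e^{h^{-1/2}}$, and $\theta=O(e^{-c/h})$ on $\overline\Omega\setminus B(x_0,h^{C_1}/2)$. So if $m\geq1$, the integral in \eqref{e:second} has modulus at least $m^2/2$. By \eqref{e:sQ} the trace norm of $R$ is $O(h^{1-d}m)$. Thus \eqref{e:hess} gives $m^2\leq e^{Ch^{-1/2}}m$. In all cases,
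$$m\leq e^{Ch^{-1/2}}.$$

Finally, $(I+\tilde VK)^{-1}=I-\tilde VQ$, so
$$|F|^{-2}\det(I+K^*K)=\det\big((I-\tilde VQ)^*(I-\tilde VQ)+Q^*Q\big)\leq\prod_j\big(1+C(1+m)s_j(Q)\big)^2.$$
By \eqref{e:sQ} and \eqref{e:decay}, the logarithm of the right side is $O(h^{1-d}h^{-1/2})$.
\end{proof}

\subsection{Proof of Theorem \ref{t:weyl}}
For integers $n$, let $u_n(z)=n^{-d}\log|F(nz)|$. By \eqref{e:Fup}, \eqref{e:Phi}, Proposition \ref{p:nocancel} and the Borel--Cantelli lemma, $u_n(z)\to\Phi(z)$ almost surely for each $z$ with $\Im z<0$. By Fubini's theorem, almost surely this holds for almost every $z$. The $u_n$ are subharmonic and locally uniformly bounded above, so they converge to $\Phi$ in $L^1_{\rm loc}(\{\Im z<0\})$.

The convergence holds in $L^1$ up to $\R\setminus\{0\}$. Indeed, let $I\subset\R\setminus\{0\}$ be a compact interval and $0\leq y\leq1$. Take a rectangle whose top side contains $I-iy$ in its interior and which contains a fixed point where $u_n$ converges. Estimating $u_n$ at that point by harmonic measure bounds $\int_I|u_n(x-iy)|dx$ uniformly in $n$ and $y$.

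For $\varphi\in C_c^\infty(\C\setminus\{0\})$, Green's formula gives
$$n^{-d}\sum_\lambda\varphi(\lambda/n)=\frac1{2\pi}\int_{\Im z<0}u_n\Delta\varphi+O(n^{-2}).$$
Here we estimated the boundary terms by \eqref{e:Freal}, after using the Cauchy--Riemann equations and integrating by parts along $\R$. So the rescaled counting measures converge on $\C\setminus\{0\}$ to $\mathfrak m_\Omega:=\frac1{2\pi}\Delta(1_{\Im z<0}\Phi)$. This is a positive measure, and it is homogeneous because $\Phi(rz)=r^d\Phi(z)$. Summing over dyadic annuli gives $N(r)=O(r^d)$, so no mass concentrates at the origin. The convergence extends from integer to real $r$ by uniform continuity of $\varphi$. Circles have measure zero, so $r^{-d}N(r)\to c_\Omega$. Radial test functions give $c_\Omega=\frac d{2\pi}\int_{-\pi}^0\Phi(e^{i\theta})d\theta$.

For arbitrary $V$, the argument principle in a half annulus and \eqref{e:Freal} give
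$$\int_1^rN(t)\frac{dt}t=\frac1{2\pi}\int_{-\pi}^0\log|F(re^{i\theta})|d\theta+O(r^{d-2}).$$
The upper bound now follows from \eqref{e:Fup}, \eqref{e:Phi} and Fatou's lemma. For a ball $B$ and the potential $1_B$, Zworski \cite{Z2} proved that $N(r)\sim cr^d$ with $c>0$, so $c_B>0$. Singular values increase with the domain, so $c_\Omega\geq c_B>0$ when $B\subset\Omega$.\qed

\section{Purely Imaginary Resonances}\label{s:imag}

In this section we prove Theorem \ref{t:imag}. Take $\Omega$ strictly star-shaped about $0$, so that $r\overline\Omega\subset r'\Omega$ for $r<r'$. For $\tau>0$, the operator $K=R_0(-i\tau)-R_0(i\tau)$ is convolution with a real, even, smooth function, and $\Delta K=\tau^2K$.

Let $\mc X$ be the space of $f\in H^{-1}(\R^d)$ supported in $\overline\Omega$, with squared norm $\langle R_0(i\tau)f,f\rangle$. The form $\langle Kf,f\rangle$ defines a compact self-adjoint operator on $\mc X$. A vector $f$ has eigenvalue $-1$ exactly when $R_0(-i\tau)f\in H^1_{\rm loc}$ vanishes in $\Omega$. Such functions are the Dirichlet resonant states at $-i\tau$, extended by zero. Dilation by $\tau$ identifies this operator with the one for $\tau=1$ on $\tau\Omega$. By the min-max principle, its negative eigenvalues are therefore nonincreasing in $\tau$. They are continuous, and none equals $-1$ on an interval because resonances are discrete. So, as in \cite{LP},
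$$N_{\rm im}(\tau)=m(\tau)+O(1),\qquad m(\tau):=\#\{\text{eigenvalues}\leq-1\}.$$

Let $n_\pm(r,t)$ be the number of eigenvalues of $\pm K$ on $L^2(r\Omega)$ which exceed $e^{t\tau}$. Fix $\e>0$ and a radial $0\leq\theta\in C_c^\infty$, $\theta\not\equiv0$, supported near $0$. Then $K(\theta*f)=c_\tau Kf$, where $c_\tau=\int\theta(x)e^{\tau x_1}dx$ grows exponentially. So the map $f\mapsto c_\tau^{-1}\theta*f$ preserves the form $\langle Kf,f\rangle$. It has exponentially small norm both from $L^2((1-\e)\Omega)$ to $\mc X$ and from $\mc X$ to $L^2((1+\e)\Omega)$.

We can also reverse the sign of the form. Let $\mc D=\tau^{-1}\sum\gamma_j\partial_j$, where the $\gamma_j$ are anticommuting Hermitian matrices with $\gamma_j^2=1$. Then $\mc D^*=-\mc D$ and $\mc D^2K=K$, so $\langle K\mc Df,\mc Df\rangle=-\langle Kf,f\rangle$ for vector valued $f$. The map $f\mapsto c_\tau^{-1}\mc D(\theta*f)$ is also exponentially small, and passing to vectors multiplies all counts by the same number. Hence for some $c>0$, large $\tau$, and both signs,
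$$n_\pm(1-\e,-c)\leq m(\tau)\leq n_\pm(1+\e,c).$$
The sum $n_++n_-$ counts singular values. Rescaling and using Theorem \ref{t:sing},
$$(1-\e)^{d-1}n_{-i}(0-)\leq\liminf\frac{2m(\tau)}{\tau^{d-1}}\leq\limsup\frac{2m(\tau)}{\tau^{d-1}}\leq(1+\e)^{d-1}n_{-i}(0+).$$
Since $n_{-i}(0+)\leq n_{-i}(0-)$, the limit exists and $n_{-i}$ is continuous at $0$. The limit is positive by the lower bound $N_{\rm im}(r)\geq cr^{d-1}$ of \cite{LP}.\qed

\appendix

\section{Sums of Gaussians}\label{a:gauss}

In this appendix we prove Theorem \ref{t:gauss}. Its hypothesis says that $G$ is a coboundary in a complex of holomorphic functions. We enlarge the complex, independently of $h$, until it has no cohomology in negative degrees. A Gaussian coboundary is then the coboundary of a cochain with constant coefficients, and such a relation holds for every $h$.

Fix an ultrafilter $\mc U$ on $(0,1]$ which converges to $0$. Two families indexed by $h$ are identified if they agree on a set in $\mc U$. For a family of numbers, put $\ord c=\lim_{\mc U}h\log|c_h|$.

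\subsection{Complexes of cells}
A \emph{cell} is a pair $e=(K_e,\phi_e)$, with $K_e\subset D$ compact, convex and nonempty, and $\phi_e$ the real part of a polynomial of degree at most two. A \emph{morphism} between finite lists of cells is a complex matrix whose entry from $e$ to $e'$ vanishes unless
$$K_{e'}\subset K_e\qquad\text{and}\qquad\phi_e\leq\phi_{e'}\text{ on }K_{e'}.$$
A \emph{complex} $(C,\dd)$ is a bounded cochain complex in this additive category. It is \emph{contractible} if $\dd\mathsf s+\mathsf s\dd=1$ for a matrix $\mathsf s$ of degree $-1$ which is subject only to the first of the two conditions. None of these objects depends on $h$ or $\mc U$.

We attach three kinds of complexes of vector spaces to $C$.
\begin{itemize}
\item For a polynomial $q$ of degree at most two, $C\langle q\rangle$ has as basis the cells with $\Re q<\phi_e$ on $K_e$.
\item For $w\in D$ and $t\in\R$, $C\langle w,t\rangle$ has as basis the cells with $w\in K_e$ and $t<\phi_e(w)$.
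\item $\mc O(C)=\bigoplus_e\mc O(e)$. Here $\mc O(e)$ consists of the germs at $K_e$ of families $f_h$, holomorphic on an $h$-independent neighborhood $U$ of $K_e$, with $\ord\sup_U|f|e^{-\phi_e/h}<0$.
\end{itemize}
These are related by the following observation. A finite dimensional space of families with $\ord<\infty$ has a basis $b_i$ adapted to the filtration by order, so that $\ord\sum c_ib_i=\max\{\ord b_i:c_i\neq0\}$. Hence:
\begin{equation}\label{e:flat}
\parbox{0.82\textwidth}{if the components of a cocycle satisfy $\ord f_e<t_e$, then it equals $\sum b_i\gamma_i$, where each $\gamma_i$ is a cocycle with entries in $\C$ involving only cells with $\ord b_i<t_e$.}
\end{equation}
The same is true for germs of holomorphic families at a point $w$, with $\ord f:=\inf_{U\ni w}\ord\sup_U|f|$.

We use two operations on a contractible complex $C$. Each gives a morphism $C\to C'$, and $C'$ is contractible because it is a cone of contractible complexes.

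\emph{Cutting.} Given a real hyperplane, let $C_\pm$ and $C_0$ be obtained by intersecting all cells with the two closed half spaces and with the hyperplane, discarding empty cells. Let $C'$ be the total complex of $C_+\oplus C_-\to C_0$.

\emph{Attaching.} Let $\theta:P\to C$ be a morphism from a complex in degrees $\leq-1$. Let $P'$ be $P$ with its weights lowered by a constant so large that $\mathsf s\theta$ is a morphism on $P'$. Using this homotopy, $\theta$ extends to the cone $\hat P$ of $P'\to P$, which is contractible. Let $C'$ be the cone of $\hat P\to C$. Then $C'$ differs from $C$ only in degrees $\leq-2$, and $\theta$ is null homotopic in $C'$.

\begin{lemma}\label{l:tower}
Starting from any contractible $C_0$, there is a sequence $C_0\to C_1\to\cdots$ of cuts and attachments, independent of $\mc U$, such that
\begin{enumerate}
\item each cell is eventually cut into arbitrarily small pieces;
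\item $\varinjlim C_j\langle q\rangle$ is exact in degrees $\leq-1$ for every $q$;
\item $\varinjlim C_j\langle w,t\rangle$ is exact in degrees $\leq-2n-1$ for every $w,t$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\Bbbk\subset\C$ be a countable field containing $i$ and the coefficients of the weights and matrices of $C_0$. Consider complexes and morphisms defined over $\Bbbk$ whose cells are cut out of $D$ and the cells of $C_0$ by rational hyperplanes. There are countably many. By a diagonal enumeration, we can arrange that each such morphism $P\to C_j$, with $P$ in degrees $\leq-1$, is attached at some later stage. We can also arrange that for each rational box we cut successively along all its walls infinitely often. This gives (1). For (2) and (3) it is enough to consider cocycles $\gamma$ with entries in $\Bbbk$.

Let $\gamma\in C_j\langle q\rangle$ have degree $k\leq-1$. Choose $q'$ over $\Bbbk$ with $\Re q<\Re q'$ on $D$ and $C_j\langle q'\rangle=C_j\langle q\rangle$. Then $\gamma$ is a morphism to $C_j$ from the cell $(D,\Re q')$ placed in degree $k$. Attaching it makes $\gamma$ a coboundary.

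Let $\gamma\in C_j\langle w,t\rangle$ have degree $k\leq-2n-1$. For a small rational open box $U\ni w$ and a rational $t'$ slightly larger than $t$, $\gamma$ is a morphism from the cell $(D\cap\overline U,t')$ to the intersection of $C_j$ with $\overline U$. This remains true at later stages. Cutting a complex $C$ along the walls of $U$ produces a subcomplex $C_U$ whose cells are the $K_e\cap\Gamma$, for $\Gamma$ a closed face of $\overline U$, with degree raised by $\operatorname{codim}\Gamma\in[0,2n]$. It depends functorially on the intersection of $C$ with $\overline U$, and $C_U\langle w,t\rangle=C\langle w,t\rangle$. So at a later stage $\gamma$ is the image of a cocycle under a morphism from $(D,t')_U$, which lies in degrees $k,\dots,k+2n\leq-1$. Attaching this morphism makes $\gamma$ a coboundary.
\end{proof}

\subsection{Cohomology of the limit}
Put $\mc O_\infty=\varinjlim\mc O(C_j)$.

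\begin{lemma}\label{l:sheaf}
We have $H^0(\mc O(C_0))\cong H^0(\mc O_\infty)$, and $H^k(\mc O_\infty)=0$ for $k\leq-2n-1$.
\end{lemma}

\begin{proof}
The space $\mc O(e)$ consists of the sections of a sheaf supported on $K_e$. Dividing by the exponential of a polynomial, we may take $\phi_e=0$. The sheaf has a fine resolution by families of $(0,p)$-forms $u$ for which $u$ and $\bar\partial u$ are locally exponentially small in $L^2$. On a bounded convex open set $\bar\partial$ is solvable in $L^2$ \cite[Theorem 4.4.2]{Ho}, with a constant which does not involve $h$. So the sheaf has no higher cohomology.

A cut is a quasi-isomorphism on stalks, and therefore on $\mc O(\cdot)$. An attachment does not change degrees $\geq-1$. This proves the first assertion. Since $D$ is compact, the terms of $\mc O_\infty$ are the sections of the limit sheaves, and these are again acyclic. By Lemma \ref{l:tower}(3) and \eqref{e:flat}, the limit complex of sheaves is exact in degrees $\leq-2n-1$. For such $k$, with $\mc Z^k$ the sheaf of cocycles,
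$$H^k(\mc O_\infty)=H^1(D,\mc Z^{k-1})=\dots=H^{2n+1}(D,\mc Z^{k-2n-1})=0,$$
because $D$ has dimension $2n$.
\end{proof}

Let $\mc K_q\subset\mc O_\infty$ be the joint kernel of the operators $h\partial_i-\partial_iq$, $1\leq i\leq n$. Its elements have components $c_ee^{q/h}$ with $\ord c_e<\min_{K_e}(\phi_e-\Re q)$. By \eqref{e:flat} and Lemma \ref{l:tower}(2), applied to $q$ plus constants, $\mc K_q$ is exact in degrees $\leq-1$.

\begin{lemma}\label{l:derham}
If $H^l(\mc O_\infty)=0$ for all $l<k$, then $H^k(\mc K_q)$ maps isomorphically onto the joint kernel of the $h\partial_i-\partial_iq$ in $H^k(\mc O_\infty)$.
\end{lemma}

\begin{proof}
Let $\alpha$ be a holomorphic form of positive degree with coefficients in $\mc O(e)$, closed for $h\partial-\partial q\wedge$. Apply the Poincar\'e lemma to $e^{-q/h}\alpha$ near a convex subset of $K_e$ on which $\phi_e-\Re q$ has small oscillation. This gives a primitive which still satisfies the strict bound defining $\mc O$. By Lemma \ref{l:tower}(1), the twisted de Rham complex of each term of $\mc O_\infty$ is therefore a resolution, of length $n$, of the corresponding term of $\mc K_q$. The lemma is the statement in lowest degree of the spectral sequence of this double complex.
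\end{proof}

The next proposition is proved in Appendix \ref{a:vector}.

\begin{prop}\label{p:vector}
If $H^k(\mc O_\infty)\neq0$, then for some polynomial $q$ of degree at most two it contains a nonzero class annihilated by all the $h\partial_i-\partial_iq$.
\end{prop}

\begin{proof}[Proof of Theorem \ref{t:gauss}]
Write $G=ce^{q/h}$ and $G_\alpha=c_\alpha e^{q_\alpha/h}$. We may assume that the $c_\alpha$ span $\C^J$, so that they define an exact sequence
$$0\to\C^{M-J}\to\C^M\to\C^J\to0.$$
Make this a contractible complex $C_0$ in degrees $-2,-1,0$, with cells $(D,-A)$, $(D,\Re q_\alpha)$ and $(D,A)$, where $A$ is large. Choose $\mc U$ to contain the given sequence. Then $G$ is a coboundary in $\mc O(C_0)$.

If $\mc O_\infty$ had cohomology in a negative degree, there would be a lowest such degree by Lemma \ref{l:sheaf}. Proposition \ref{p:vector} and Lemma \ref{l:derham} would then contradict the exactness of one of the complexes $\mc K_{q'}$. So $H^k(\mc O_\infty)=0$ for $k<0$. By Lemma \ref{l:derham} again, $H^0(\mc K_q)\to H^0(\mc O_\infty)$ is injective. Hence $G$ is a coboundary in $\mc K_q$. Apply to the coefficients of a primitive a $\C$-linear functional on families of numbers which takes $1$ to $1$ and vanishes on families of negative order. This shows that $c$ is a coboundary in $C_j\langle q\rangle$ for some $j$.

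The last statement does not involve $\mc U$. Multiplying by $e^{q/h}$ and using Lemma \ref{l:sheaf}, we see that $G$ is a coboundary in $\mc O(C_0)$ for every $\mc U$. If the conclusion failed along a sequence $h\to0$, an ultrafilter containing that sequence would give a contradiction.
\end{proof}

\section{Gaussian Vectors}\label{a:vector}

In this appendix we prove Proposition \ref{p:vector}. The idea is that if no further linear operator has an eigenvector, then the size of every class is a convex function of translation in phase space. Convexity produces far more than $h^{-n}$ independent classes, which is more than holomorphic functions of $n$ variables can supply.

\subsection{The size of a class}
Fix a stage $C_j$ at which a nonzero class is represented. Let $\mc Z$ be the space of cocycles of degree $k$ in $\mc O(C_j)$, and let $\mc B\subsetneq\mc Z$ consist of those which become coboundaries in $\mc O_\infty$. For $g\in\bigcup_te^{t/h}\mc Z$ put
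$$\nu(g)=\inf\{t:e^{-t/h}g\in\mc B\}.$$
For $v=(a,b)\in\C^{2n}$ let
$$\ell_v=a\cdot h\partial+b\cdot w,\qquad W(v)g(w)=e^{\ell_v/h}g(w)=e^{(b\cdot w+a\cdot b/2)/h}g(w+a).$$
With $\sigma$ the standard complex symplectic form, $[\ell_v,\ell_{v'}]=h\sigma(v,v')$ and $W(v)W(v')=e^{\sigma(v,v')/2h}W(v+v')$. We need four properties.
\begin{itemize}
\item[(a)] $\mc B=\{\nu<0\}$, $\nu(g+g')\leq\max(\nu(g),\nu(g'))$, and $\nu(cg)=\ord c+\nu(g)$.
\item[(b)] There is $A_0$ such that $\nu(g)\leq A_0+\ord\sup_U|g|$ for every neighborhood $U$ of the cells.
\item[(c)] If $g\in\mc B$, there is $\e>0$ such that $\int_{|v|\leq\e}W(v)g\,d\mu_h(v)\in\mc B$ whenever $\|\mu_h\|\leq e^{\e/h}$. The same holds for $\mc Z$.
\item[(d)] If $\nu(g)$ is finite, there are linear functionals $\varphi_h$ with $\varphi(g)=e^{\nu(g)/h}$ and $\ord\varphi(s)\leq\nu(s)$ for all $s$.
\end{itemize}
Properties (a) and (c) hold because $g$ and its primitive satisfy strict bounds on fixed neighborhoods, and $W(v)$ commutes with constant matrices. Property (b) follows from $g=\dd\mathsf sg$.

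For (d), normalize so that $\nu(g)=0$. Specifying a stage, a neighborhood and a margin in the bounds, and taking finite sums, we write $\mc B=\bigcup_l\{s:s_h\in B_{l,h}\}$ with $B_{l,h}$ absolutely convex and increasing in $l\in\mathbb N$. Since $g\notin\mc B$, the largest $l=l(h)\leq1/h$ with $g_h\notin B_{l,h}$ tends to infinity along $\mc U$. The Hahn--Banach theorem gives $\varphi_h$ with $\varphi_h(g_h)=1$ and $|\varphi_h|\leq1$ on $B_{l(h),h}$. By (b), $\varphi_h$ is continuous for the supremum norm on any fixed neighborhood, so it commutes with the integrals below.

Put $u_s(v)=\nu(W(v)s)$. By (c), $u_s$ is upper semicontinuous, and $\nu(W(v_h)s)=u_s(v)$ if $v_h\to v$. Also, by (c) and Cauchy's formula, the $\ell_v$ preserve $\mc Z$ and $\mc B$.

\subsection{Proof of Proposition \ref{p:vector}}
Consider $f\in\mc Z\setminus\mc B$, a subspace $I\subset\C^{2n}$ on which the projection $\pi(a,b)=a$ is injective, and a linear form $c$ on $\C^{2n}$, such that
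$$(\ell_v-c(v))f\in\mc B\quad\text{for all }v\in I.$$
Choose these with $p=\dim I$ maximal. The commutation relation shows that $I$ is isotropic. If $p=n$, then $I$ is the graph of a symmetric matrix and we are done. Suppose that $m=n-p>0$.

Replace $\ell_v$ by $\ell_v-c(v)$ and modify $W(v)$ accordingly. Multiplying $f$ by a small exponential, we may assume $\nu_0:=\nu(f)>0$. Write $\C^{2n}=I\oplus I'\oplus E$, with $I'$ isotropic and dual to $I$, and $E$ the symplectic complement of $I\oplus I'$. Thus $\dim E=2m$. Since $\pi$ maps $I^\sigma=I\oplus E$ onto $\C^n$, the $v\in E$ with $\pi v\in\pi I$ form a proper subspace $E_0$.

Let $\e_0$ be a constant in (c) for $f\in\mc Z$ and for $\ell_vf\in\mc B$, $v$ in a basis of $I$. We also require $f$ to be exponentially bounded within $3\e_0$ of the cells. Fix $\e\ll\e_0$, and let $\mc S$ be the set of families
$$s=\int_{v\in E,\ |v|\leq\e}W(v)f\,d\mu_h(v),\qquad\|\mu_h\|\leq e^{\e/h}.$$

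\emph{Step 1: for $s\in\mc S$, the function $u_s^+=\max(u_s,0)$ is convex on $\{v\in E:|v|<\e\}$.} Suppose that midpoint convexity fails on a segment $[v_0-v,v_0+v]$ with $v\notin E_0$. Then there is an affine function $l>0$ on $[-1,1]$ such that $F(t)=e^{-l(t)/h}W(v_0+tv)s$ has $F(\pm1)\in\mc B$ and $\nu(F(0))>0$. Put
$$g_\tau=\int_{-1}^1e^{it\tau/h}F(t)dt.$$
By Lemma \ref{l:kernel} and (b), $F(0)-\int g_\tau d\kappa_h(\tau)\in\mc B$. Using (d) for $F(0)$, we find bounded real $\tau_h$ with $g:=g_{\tau_h}\notin\mc B$. By (c), $g\in\mc Z$ and $\ell_xg\in\mc B$ for $x\in I$. Integration by parts gives
$$(\ell_v-c_h)g=h\big[e^{it\tau_h/h}F(t)\big]_{-1}^1\in\mc B$$
with $c_h$ bounded. Applying $W(v_h)$ with a suitable $v_h\to0$ in $E$, we may replace $c_h$ by $\lim_{\mc U}c_h$. This contradicts the maximality of $I$.

So the bounded function $u_s^+$ is convex in every direction outside $E_0$. These directions contain a real basis, so $u_s^+$ is continuous. They are dense, so it is convex.

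\emph{Step 2: many points of phase space.} Near $0\in E$, $u=u_f$ is positive and convex. By Alexandrov's theorem, at almost every $x$ the gradient $\nabla u$ is differentiable, with derivative $H\geq0$. For such $x$ put
$$f_x=e^{(\nu_0-u(x))/h}W(x)f,\qquad\rho_x(v)=\nabla u(x)\cdot v+\tfrac12\Re\sigma(v,x).$$
There are $C_1$ and a set $\Gamma$ of positive measure, as close to $0$ as we like, such that $\nu(f_x)=\nu_0$ and
\begin{equation}\label{e:quad}
u_{f_x}(v)\leq\nu_0+\rho_x(v)+C_1|v|^2\qquad\text{for }x\in\Gamma,\ v\in E,\ |v|\leq1/C_1.
\end{equation}
The derivative of $x\mapsto\rho_x$ is the sum of $H\geq0$ and a nondegenerate antisymmetric matrix, so it is invertible. By the area formula, $\rho(\Gamma)$ has positive outer measure in the real dual of $E$, which has dimension $4m$.

\emph{Step 3: many vectors at each point.} This step is a quantitative form of Joseph's proof of Bernstein's inequality for the Weyl algebra; see \cite[Chapter 9]{Co}. Fix $x\in\Gamma$ and a small $\delta>0$. Let $N=\lceil\delta^2/h\rceil$ and $\kappa^2=2\pi ih/N$. Identify $\mathbb Z^{2m}$ with the lattice generated by a symplectic basis of $E$. With $\hat\rho_x$ the complex linear form whose real part is $\rho_x$, put $U(\alpha)=e^{-\hat\rho_x(\kappa\alpha)/h}W(\kappa\alpha)$. Then
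$$U(\alpha)U(\beta)=e^{\pi i\sigma(\alpha,\beta)/N}U(\alpha+\beta),\qquad\alpha,\beta\in\mathbb Z^{2m}.$$
Take $\varphi$ from (d) for $f_x$, and write $[P]=e^{-\nu_0/h}\varphi(Pf_x)$. We claim that the matrix $\Psi=([U(\alpha)U(\beta)])_{|\alpha|_\infty,|\beta|_\infty\leq3N}$ has
\begin{equation}\label{e:bern}
s_{N^m}(\Psi)\geq\tfrac12N^{-2m}.
\end{equation}
Let $\Lambda=\{0,\dots,N-1\}^{2m}$. For $\xi\in\C^\Lambda$ put $P=\sum\xi_\gamma U(\gamma)$ and $M(\xi)=([U(\alpha)PU(\beta)])_{|\alpha|_\infty,|\beta|_\infty\leq2N}$. Orthogonality of characters gives
$$\xi_\gamma=N^{-2m}\sum_{\beta\in\Lambda}[U(-\beta)U(-\gamma)PU(\beta)],$$
so $|\xi|_\infty\leq\|M(\xi)\|$. On the other hand $|M(\xi)y|\leq|\xi|_1|\Psi y|$, where $y$ is extended by zero, and likewise for the transposes. So there are orthogonal projections $\Pi_1,\Pi_2$ of rank less than $N^m$, independent of $\xi$, with
$$\|M(\xi)-\Pi_1M(\xi)\Pi_2\|\leq2s_{N^m}(\Psi)|\xi|_1.$$
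Counting dimensions, there is $\xi\neq0$ with $\Pi_1M(\xi)\Pi_2=0$. This proves \eqref{e:bern}.

Let $Y_x$ be the span of the first $N^m$ right singular vectors of $\Psi$. For a family of unit vectors $y\in Y_x$, consider $s=\sum y_\beta U(\beta)f_x\in\mc S$. We have $|\kappa\alpha|\leq C_2\delta$ for $|\alpha|_\infty\leq3N$. By \eqref{e:bern} and (d), $u_s-\rho_x\geq\nu_0$ at some point of the ball $|v|\leq C_2\delta$. By \eqref{e:quad}, since the sum has polynomially many terms, $u_s-\rho_x\leq\nu_0+C\delta^2$ on the ball $|v|\leq4C_2\delta$. Step 1 now implies that $|u_s-\rho_x-\nu_0|\leq C\delta^2$ on the smaller ball. In particular, $u_s$ is convex there, and its subdifferential satisfies
\begin{equation}\label{e:subdiff}
\partial u_s(0)\subset B(\rho_x,C_3\delta).
\end{equation}
The constants do not depend on $\delta$, $x$ or $y$.

\emph{Step 4: independence.} By Step 2 we can choose a finite set of at least $c\delta^{-4m}$ points $x\in\Gamma$ for which the $\rho_x$ are $3C_3\delta$-separated. Let $Y=\bigoplus Y_x$, so that
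$$\dim Y\geq c\delta^{-2m}h^{-m}.$$
For $y\in Y$, let $s(y)=\sum_xs_x$ be the corresponding sum. We claim that
\begin{equation}\label{e:indep}
\nu(s(y))>0\quad\text{for every family of unit vectors }y\in Y.
\end{equation}
By Step 3, $\nu_*:=\max_x\nu(s_x)\geq\nu_0-C\delta^2>0$. For the $x$ attaining the maximum, the compact convex sets $\partial u_{s_x}(0)$ are disjoint by \eqref{e:subdiff}. An exposed point of the convex hull of their union lies in exactly one of them. So there is a direction $v$ in which exactly one of these $u_{s_x}$ has the largest derivative. By (a), $u_{s(y)}(tv)=u_{s_x}(tv)$ for this $x$ and small $t>0$. Letting $t\to0$ and using upper semicontinuity gives $\nu(s(y))\geq\nu_*$.

\emph{Step 5: the contradiction.} Let $L=\lceil\e^2/h\rceil$ and $\kappa'^2=2\pi ih/L$. Using dual bases of $I$ and $I'$, define $X_\alpha=W(\kappa'\alpha)$ with $\alpha\in\mathbb Z^p$ regarded as a vector in $I$, and $X'_\beta=W(\kappa'\beta)$ with $\beta$ regarded as a vector in $I'$. Then $X_\alpha X'_\beta=e^{2\pi i\alpha\cdot\beta/L}X'_\beta X_\alpha$. With indices in $\{0,\dots,L-1\}^p$, consider
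$$g=\sum_\beta X'_\beta\,s(y_\beta),\qquad y_\beta\in Y,\quad\max|y_\beta|=1.$$
The parameters range over a space of dimension at least $c\e^{2p}\delta^{-2m}h^{-n}$. Every such $g$ is bounded by $e^{C/h}$ within $2\e_0$ of the cells, with $C$ independent of $\delta$. For any $A$, we can force $|g|\leq e^{-A/h}$ within $\e_0$ of the cells by requiring $g$ to vanish to order $C_A/h$ at a fixed finite set of points. These are $O_A(h^{-n})$ linear conditions, so they have a solution if $\delta$ is small.

Let $|y_{\beta_0}|=1$. If $A$ is large, (b) gives
$$L^{-p}\sum_\alpha X_\alpha X'_{-\beta_0}g=L^{-p}\sum_{\alpha,\beta}e^{2\pi i\alpha\cdot(\beta-\beta_0)/L}X'_{\beta-\beta_0}X_\alpha s(y_\beta)\in\mc B.$$
Now $X_\alpha-1=h^{-1}\int_0^1W(t\kappa'\alpha)\ell_{\kappa'\alpha}\,dt$, and $\ell_{\kappa'\alpha}$ commutes with $W(v)$ for $v\in E$. So by (c), applied to $\ell_vf\in\mc B$ for $v\in I$, replacing $X_\alpha$ by $1$ on the right changes the sum by an element of $\mc B$. What remains is $s(y_{\beta_0})$. Hence $s(y_{\beta_0})\in\mc B$, contradicting \eqref{e:indep}. Therefore $p=n$.\qed

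\end{document}
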